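# Extrapolating the local structure of a finite population

Claude

*Autonomous unpublished manuscript*

**Abstract.** The profile of an urn of $k$ balls can be learned from $\omega(k/\log k)$ random balls. We show that this is a case of a general law which needs neither symmetry nor independent types. Every stable statistic that can be computed with $q$ adaptive lookups into the full population can be estimated from a random $O(q/\log k)$ fraction of it, and this fraction is optimal. In particular, for estimating Lipschitz functionals of a distribution on $k$ points to constant accuracy, $q$ conditional samples can always be replaced by $O(qk/\log k)$ ordinary ones. For sparse networks we obtain a complete characterization. The local (Benjamini–Schramm) profile can be learned from the subgraph induced on a random fraction $p$ of the vertices if and only if $p\log k\to\infty$. Nothing else can be learned at this scale: the limiting minimax risk of every Lipschitz graph parameter is exactly half of its local modulus of continuity. The proofs combine interpolation in $H^\infty$ with a cluster expansion of the law of the sample.

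## 1 Introduction

A population of at most $k$ individuals is surveyed by keeping each of them independently with probability $p$. In the simplest case the individuals are balls that carry only a color. Jana, Polyanskiy and Wu [JPW20] proved that the *profile*, the empirical distribution of the sizes of the color classes, can then be estimated with total variation error $O(1/(p\log k))$. A vanishing fraction $p=\omega(1/\log k)$ of the urn therefore suffices.

Their argument uses two special features of the urn: it splits into classes that are sampled independently, and the target is an average over these classes. Both are lost when individuals are related to one another, as are the vertices of a network, the rows of a database or the points of a metric space. This paper asks what can be extrapolated in such populations.

Let $U$ be a finite set of possible records, let $D\subset U$ be the population, and let $S\subset D$ be the sample. A *lookup* submits an ordered list of records of any length. It returns the first one that belongs to $D$, which is then said to be *found*, or reports that there is none. One lookup can return a uniformly random individual with a given property or the nearest neighbor of a point, or certify that a vertex has no further neighbors.

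A *$q$-probe* is a randomized algorithm that makes at most $q\ge1$ adaptive lookups and outputs a symbol in $[M]=\{1,\dots,M\}$. Write $\pi(D)$ for the law of its output, and $\|\cdot\|_{\rm TV}=\frac12\|\cdot\|_1$. The sample cannot answer a single lookup reliably. Nevertheless, it recovers the output law of any probe.

**Theorem 1.** *Fix a $q$-probe, a rate $0<p\le1/2$ and an integer $t\ge M$. There is an estimator $\hat\pi\in\mathbb R^M$, computed from at most $t(1+\log t)$ runs of the probe on subsets of $S$, with the following property. For every $D$ there is a random subset $D'\subset D$ such that*
$$
\mathbb E|D\setminus D'|\le \frac{qt}{p},\qquad 
\mathbb E\|\hat\pi-\pi(D')\|_{\rm TV}\le 4^q\Big(\frac Mt\Big)^{p/32}. \tag{1}
$$

The passage to $D'$ is unavoidable, since a probe may ask about one named individual. It is harmless for statistics that are stable under a few deletions. For constant $M$ and $t\approx\sqrt k$, the error in (1) is small once $p\ge Cq/\log k$, and only $O(\sqrt k\log k)$ individuals are deleted.

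For example, a probe may pick a uniform color and count its balls up to $q$. Its output law is within $1/q$ of the profile, and $q\asymp p\log k$ recovers the upper bound of [JPW20].

For networks, Theorem 1 has an exact converse. Fix $\alpha\in(1,2]$ and $L>0$. Let $\mathcal G_k$ be the set of simple graphs $G$ with
$$V(G)\subset[k],\qquad \sum_v\deg(v)^\alpha\le Lk.$$
Vertices are sampled at rate $p$, and we observe the induced subgraph $G[S]$.

Let $\pi^{(r)}(G)$ be the law of the isomorphism type of the rooted ball of radius $r$ around a uniform $v\in[k]$, with a special symbol when $v\notin V(G)$. These laws form the *local profile* of $G$ [BS01]. For a disjoint union of cliques it is equivalent to the profile of an urn. Put
$$\operatorname{dist}(G,G')=\sum_{r\ge1}2^{-r}\|\pi^{(r)}(G)-\pi^{(r)}(G')\|_{\rm TV}.$$

An isomorphism-invariant parameter $F$, possibly depending on $k$, is *Lipschitz* if $|F(G)-F(G-v)|\le1+\deg(v)$ for all $G$ and $v$. Its minimax risk and its local modulus of continuity are
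$$
R_F(k,p)=\inf_{\hat F}\sup_{G\in\mathcal G_k}\frac{\mathbb E|\hat F-F(G)|}{k},\qquad
\delta_F(\epsilon)=\limsup_{k\to\infty}\sup_{\substack{G,G'\in\mathcal G_k\\ \operatorname{dist}(G,G')\le\epsilon}}\frac{|F(G)-F(G')|}{k}.
$$
We call $F$ *local* if $\delta_F(0+)=0$.

**Theorem 2.**

1. *An estimator $\hat G$ with $\sup_{G\in\mathcal G_k}\mathbb E\operatorname{dist}(\hat G,G)\to0$ exists if and only if $p\log k\to\infty$.*
2. *For every Lipschitz parameter $F$,*
$$\lim_{A\to\infty}\ \limsup_{k\to\infty}\ R_F\Big(k,\frac A{\log k}\Big)=\frac12\,\delta_F(0+). \tag{2}$$
*Hence $F$ can be estimated consistently at every rate $p=\omega(1/\log k)$ if and only if it is local.*

Thus the degree distribution, the spectral distribution and the matching number of an arbitrary graph in $\mathcal G_k$ can be learned from a sample in which almost every vertex is isolated. A planar graph in $\mathcal G_k$ can be reconstructed up to isomorphism and $o(k)$ edits (Appendix A.1).

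The converse is not explained by larger patterns being absent from the sample. At rate $1/\log k$ the sample retains many intact connected subgraphs with almost $\log k/\log\log k$ vertices. We show that adding $o(k)$ suitably wired vertices erases all the information they carry beyond the local profile.

Our last result concerns a distribution $\mu$ on $[k]$. A *conditional sample* [CFGM16, CRS15] is a draw from $\mu(\cdot\mid B)$ for an adaptively chosen set $B$, or the report that $\mu(B)=0$. Below, $F$ takes values in $[0,1]$ and is 1-Lipschitz in total variation, and error means worst-case mean absolute error.

**Theorem 3.**

1. *Let $k\ge2$ and $0<\epsilon<1$. If $F$ can be estimated with error $\epsilon$ from $q$ conditional samples, then it can be estimated with error $4\epsilon$ from*
$$O\Big(\frac{q+\log(1/\epsilon)}{\epsilon^2}\cdot\frac{k}{\log k}\Big)$$
*i.i.d. samples.*
2. *There is an absolute constant $c>0$ such that the following holds for all large $k$ and all integers $1\le s\le\log k$. Some $F$ can be estimated with any error $\epsilon$ from $O(s/\epsilon^4)$ conditional samples, but not with error $c$ from $csk/\log k$ i.i.d. samples.*

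At constant accuracy, then, the worst-case price of $q\le\log k$ conditional samples is $\Theta(qk/\log k)$ ordinary ones. Since part 1 is deduced from Theorem 1, the rate $q/\log k$ there is optimal too.

### 1.1 Related work

The logarithmic saving in sample size was established for symmetric properties by Valiant and Valiant [VV11]. It was later sharpened for support size [WY19], unseen species [OSW16] and sorted distributions [HJW18], among others. The closest work is [JPW20]. From it, and from [MS13, PSW17, PW19], we take the view of extrapolation as analytic continuation. The one-dimensional measure in Lemma 8 is a smoothed version of the function used for the lower bound in [JPW20]. Interpolation by Blaschke products is classical in optimal recovery [Osi76].

Conversions of queries into samples are known for algorithms that read $q$ positions of a string [GR16, FLV15]. For robust adaptive algorithms, Dall'Agnol, Gur and Lachish [DGL23] obtain sample size $k^{1-1/O(q^2\log^2q)}$. A lookup may inspect arbitrarily many positions, so these results do not apply, and Theorem 3 rules out a polynomial saving. Our first step, which fixes the influential records, is analogous to their use of sunflower kernels. Conditional sampling from a finite data set was studied in [GTZ17].

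Inference from induced subgraphs goes back to Frank [Fra78, Fra80]. Later work treats particular targets, such as the degree distribution [ZKS15] and the number of components [KW20]. The pair of cycle graphs in Appendix B.3 appears in [KW20]. For bounded degrees, locality is known to characterize estimation from a constant number of explored neighborhoods [Ele10]. Theorem 2 shows that the same notion governs passive sampling.

Our lower bound uses Dobrushin's induction for polymer models [Dob96], and the expression of logarithmic coefficients through connected subgraph counts [CF16, PR17]. We apply both in a Banach algebra, to the entire law of the sample.

Section 2 constructs the estimator, and Section 3 bounds its extrapolation error, which completes the proof of Theorem 1. Section 4 gives the construction behind the lower bounds. Appendix A discusses consequences and open problems, and the other appendices contain the remaining proofs.

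## 2 Extrapolation estimator and statistical guarantees

Write $T_z$ for the random subset of $T$ that keeps each element independently with probability $z$.

Once its internal randomness is fixed, a probe is a decision tree. It asks questions of the form "is $u$ present?", and scans each list up to the first positive answer. We may assume that no question is repeated. A leaf is then described by the disjoint sets $Y^+$ and $Y^-$ of records with positive and negative answers, and
$$|Y^+|\le q. \tag{3}$$
This is the only property of probes that we use.

The map $z\mapsto\mathbb E\pi(D_z)$ is a polynomial. We want its value at $z=1$, and thinning the sample gives unbiased estimates for $z\le p$. These estimates need not concentrate, because a few records may influence most runs. The estimator therefore begins by fixing such records.

Let $n=\lfloor\frac18\log(t/M)\rfloor$. For $1\le j\le n$, let $\rho_j=(1+j/n)^{-1}\in[\frac12,1)$ and $z_j=p\rho_j$.

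1. Run the probe on $t$ independent copies of $S_{1/2}$. Let $H$ be the set of all records found.
2. For each $j$, run the probe on $t$ independent copies of $H\cup(S\setminus H)_{\rho_j}$. Let $\hat g_j$ be the empirical law of the outputs.
3. Output $\hat\pi=\sum_{j=1}^n\lambda_j\hat g_j$, with the weights of Lemma 5.

The analysis rests on two lemmas.

**Lemma 4.** *There is a random set $D'$ with $H\subset D'\subset D$ and $\mathbb E|D\setminus D'|\le qt/p$ such that the following holds. Let $g(z)$ be the average of $\pi(H\cup(D'\setminus H)_z)$ over the thinning, with $H$ and $D'$ held fixed. Then for every $j$,*
$$\mathbb E\|\hat g_j-g(z_j)\|_1\le2^q\sqrt{(q+1)M/t}.$$

**Lemma 5.** *For $p\le1/2$ there are real weights $\lambda_1,\dots,\lambda_n$, depending only on $n,p,q$, with $\sum_j|\lambda_j|\le p^q(8e)^n$ and the following property. For every $q$-probe and all disjoint $H,T\subset U$, the polynomial $g(z)=\mathbb E\pi(H\cup T_z)$ satisfies*
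$$\Big\|g(1)-\sum_{j=1}^n\lambda_jg(z_j)\Big\|_1\le4^qe^{-np/4}.$$

**Proof of Theorem 1.** In Lemma 4 we have $g(1)=\pi(D')$. Since $2p\le1$, the two lemmas give
$$\mathbb E\|\hat\pi-\pi(D')\|_1\le4^qe^{-np/4}+(8e)^n\sqrt{(q+1)M/t}.$$
By the choice of $n$, we have $e^{-np/4}\le e^{1/8}(M/t)^{p/32}$ and $(8e)^n\le(t/M)^{0.4}$. The right side is therefore at most
$$\big(e^{1/8}4^q+\sqrt{q+1}\big)(M/t)^{p/32}\le2\cdot4^q(M/t)^{p/32}.\qquad\blacksquare$$

For a scalar statistic the theorem takes the following form, which also specifies the stability that is needed.

**Corollary 6.** *Let $F$ take values in $[0,1]$, and let $N\ge1$ and $p\le1/2$. Suppose a $q$-probe with output in $\{0,1\}$ satisfies*
$$|\pi_1(D')-F(D)|\le\epsilon+|D\setminus D'|/N\quad\text{for all }D'\subset D \tag{4}$$
*for every $D$ in some class. Then there is an estimator with $\mathbb E|\hat F-F(D)|\le\epsilon+4^{q+1}N^{-p/64}$ on that class.*

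**Proof.** We may assume $N^{-p/64}\le1/16$, since otherwise the bound is trivial. Then $1/p\le(\log N)/64\le N^{1/4}/16$. Take $t=2\lceil\sqrt N\rceil$ and $\hat F=\hat\pi_1$. By (1) and (4), the error is at most
$$\epsilon+2\cdot4^qN^{-p/64}+\frac{4q}{p\sqrt N},$$
and the last term is at most $qN^{-1/4}$. $\blacksquare$

**Proof of Lemma 4.** Let $\xi_u=\mathbf 1\{u\in S\}$ for $u\in D$. Realize the $i$th input of Step 1 as $S\cap R_i$, where the $R_i$ are independent uniform subsets of $U$.

Given the $R_i$ and the internal randomness of the runs, Step 1 is a deterministic procedure that reads some of the bits $\xi_u$ adaptively. When run $i$ asks about $u$, the answer is negative if $u\notin D\cap R_i$, and otherwise $\xi_u$ is read. Let $Q\subset D$ index the bits that are read, so that $H=Q\cap S$. Let $\mathcal F$ be the $\sigma$-field generated by the $R_i$, the internal randomness of Step 1 and the bits read. Set
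$$D'=H\cup(D\setminus Q).$$
The event $\{u\in Q\}$ is independent of $\xi_u$. Hence $\mathbb E|D\setminus D'|\le\mathbb E|Q|=\mathbb E|H|/p\le qt/p$.

Given $\mathcal F$, the unread bits are still independent Bernoulli$(p)$, so $T=S\setminus H$ is distributed as $(D\setminus Q)_p$. Fix $\rho=\rho_j$, and let $f(T)$ be the average of $\pi(H\cup T_\rho)$ over the thinning. Then $\mathbb E[f(T)\mid\mathcal F]=g(z_j)$.

Let $w(u)$ be the probability, given $S$, that a run on $S_{1/2}$ finds $u$. Then
$$\sum_uw(u)\le q,\qquad\mathbb P[u\notin H\mid S]=(1-w(u))^t. \tag{5}$$

We compare runs on $S_{1/2}$ with runs on $H\cup T_\rho$. Only leaves with $Y^+\subset S$ can be reached. On $S_{1/2}$, such a leaf has probability $2^{-|Y^+|-|Y^-\cap S|}$. On $H\cup T_\rho$, it has probability zero if $Y^-$ meets $H$, and otherwise at most $(1-\rho)^{|Y^-\cap S|}\le2^{-|Y^-\cap S|}$. By (3), a run on $H\cup T_\rho$ therefore finds $u$ with probability at most $2^qw(u)$.

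Deleting $u$ from the input changes a run only if that run finds $u$. Thus, for $u\in T$,
$$\|f(T)-f(T\setminus\{u\})\|_2^2\le2\|f(T)-f(T\setminus\{u\})\|_{\rm TV}^2\le2\cdot4^qw(u)^2.$$
Apply the Efron–Stein inequality to each coordinate of $f$, conditionally on $\mathcal F$. Together with (5) and $w(1-w)^t\le1/(et)$, this gives
$$
\begin{aligned}
\mathbb E\|f(T)-g(z_j)\|_2^2&\le(1-p)\,\mathbb E\sum_{u\in T}\|f(T)-f(T\setminus\{u\})\|_2^2\\
&\le2\cdot4^q\,\mathbb E\sum_{u\in S}w(u)^2(1-w(u))^t\le\frac{4^qq}{t}.
\end{aligned}
$$
Given $S$ and $\mathcal F$, the vector $\hat g_j$ has mean $f(T)$ and total variance at most $1/t$. Hence $\mathbb E\|\hat g_j-g(z_j)\|_2^2\le4^q(q+1)/t$, and the Cauchy–Schwarz inequality finishes the proof. $\blacksquare$

## 3 Upper bound on the extrapolation error by $H^\infty$-interpolation

The degree of $g$ can be as large as the population. What replaces a degree bound is that (3) forces $g$ to be bounded on a large complex domain.

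**Proof of Lemma 5.** The case $n=0$ is trivial, so let $n\ge1$. Summing over leaves and using (3),
$$g(z)=\sum_{0\le i\le q,\ l\ge0}c_{il}\,z^i(1-z)^l.$$
The $c_{il}$ are nonnegative vectors, and $\sum\|c_{il}\|_1x^i(1-x)^l=1$ for $x\in[0,1]$.

For complex $z$ with $|1-z|<1$, take $x=1-|1-z|\le|z|$. A termwise comparison gives $\|g(z)\|_1\le(|z|/x)^q$. Moreover,
$$x\ge\tfrac12\big(1-|1-z|^2\big)=|z|^2\big(\operatorname{Re}(1/z)-\tfrac12\big).$$
Define $h(\zeta)=z^qg(z)$, where $z=1/(\zeta+\frac34)$. The two estimates yield
$$\|h(\zeta)\|_1\le4^q\qquad\text{for }\operatorname{Re}\zeta\ge0. \tag{6}$$

The target $z=1$ corresponds to $\zeta_0=\frac14$. The nodes $z_j$ correspond to $\zeta_j=(1+j/n)/p-\frac34\in[\frac54,\frac2p]$. Let
$$B(\zeta)=\prod_{j=1}^n\frac{\zeta_j-\zeta}{\zeta_j+\zeta}.$$
Then $|B|=1$ on the imaginary axis, and $0<B(\zeta_0)\le\prod_je^{-2\zeta_0/\zeta_j}\le e^{-np/4}$.

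The rational function
$$\frac{h(\zeta)}{B(\zeta)}\cdot\frac{2\zeta_0}{\zeta^2-\zeta_0^2}$$
is $O(|\zeta|^{-2})$ at infinity. In the right half-plane it has at most simple poles, at $\zeta_0,\dots,\zeta_n$. By (6), the sum of these residues has norm at most
$$\frac{4^q}{2\pi}\int_{\mathbb R}\frac{2\zeta_0}{y^2+\zeta_0^2}\,dy=4^q.$$
Multiplying by $B(\zeta_0)$ gives the claimed approximation, with
$$\lambda_j=-\frac{2\zeta_0B(\zeta_0)\,z_j^q}{(\zeta_j^2-\zeta_0^2)B'(\zeta_j)}.$$

It remains to bound the weights. For $i,j\ge1$ we have $|\zeta_i-\zeta_j|=|i-j|/(np)$ and $\zeta_i+\zeta_j\le4/p$. Hence
$$|B'(\zeta_j)|\ge\frac{(j-1)!\,(n-j)!}{2\zeta_j(4n)^{n-1}}.$$
Since $4\zeta_0\zeta_j\le\zeta_j^2-\zeta_0^2$ and $z_j\le p$,
$$\sum_j|\lambda_j|\le p^q\sum_{j=1}^n\frac{(4n)^{n-1}}{(j-1)!\,(n-j)!}=p^q\frac{(8n)^{n-1}}{(n-1)!}\le p^q(8e)^n.\qquad\blacksquare$$

## 4 Lower bound by masking

By Theorem 1, a sample at rate $p$ gives access to neighborhoods with about $p\log k$ vertices. We now show that all larger structure can be hidden by a small perturbation.

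Write $|G|$ for the number of vertices of $G$, and $\operatorname{ind}(J,G)$ for the number of vertex subsets of $G$ that induce a copy of $J$. The *weight* of a graph $W$ is $\operatorname{wt}(W)=\sum_v(1+\deg v)^2$.

**Proposition 7.** *For every $d\ge2$ there is a constant $C$ with the following property. Let $p\le1/C$, and let $s\ge Cp\log k$ be a positive integer. Suppose that $G,G'$ have at most $k$ vertices and degrees at most $d$, and that*
$$\sum_{J\text{ connected},\ |J|\le s}|\operatorname{ind}(J,G)-\operatorname{ind}(J,G')|\le\epsilon k.$$
*Then there are random graphs $W,W'$ with*
$$\mathbb E\operatorname{wt}(W)+\mathbb E\operatorname{wt}(W')\le Ck(2^{-s}+C^s\epsilon) \tag{7}$$
*such that the isomorphism types of the rate-$p$ samples of $G\sqcup W$ and $G'\sqcup W'$ have laws within total variation $1/k$.*

The proof expands the logarithm of the law of the sample into signed patterns, and then imitates each large pattern cheaply. We start with the imitation.

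Let $P$ denote independent binomial thinning at rate $p$ of the coordinates of $\theta\in\mathbb Z_+^j$, and let $|\theta|=\sum_i\theta_i$. The signed measure $\Delta=\delta_1-\delta_0$ on $\mathbb Z_+$ satisfies $\Delta P=p\Delta$.

**Lemma 8.** *For every $\eta\in(0,1)$ there are constants $C_0,b>0$ and signed measures $\Gamma_j$ on $\mathbb Z_+^j$, $j\ge1$, of total mass zero, such that for all $0<p\le b$,*
$$\sum_\theta(1+|\theta|)^3|\Gamma_j(\theta)|\le C_0\eta^j,\qquad\|(\Gamma_j-\Delta^{\otimes j})P\|_1\le e^{-bj/p}.$$

**Proof.** We first split $\Delta$ into a part $\gamma$ that is small and a part $\beta$ that is nearly annihilated by thinning. Identify a sequence with its generating function on the unit disk. By Cauchy–Schwarz and Parseval,
$$\|f\|_1\le|f(0)|+2\|f'\|_{H^2}. \tag{8}$$
Let $\phi(w)=e^{-w}(1+w)^{-7}$. For $c\in(0,1]$ and $u=1-x$, set
$$\beta(x)=-u\,\phi(c/u)=-\frac{u^8e^{-c/u}}{(u+c)^7},\qquad\gamma=\Delta-\beta.$$

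On the disk $\operatorname{Re}u>0$, so the fourth derivative of $\beta$ is bounded there. Hence $\sum m^8\beta_m^2<\infty$, and for some $C_1$ depending on $c$,
$$\sum_m(1+m)^3(|\beta_m|+|\gamma_m|)\le C_1.$$
Letting $x\to1$ shows that $\beta$ and $\gamma$ have total mass zero.

We have $\beta'(x)=\chi(c/u)$, where
$$\chi(w)=\phi(w)\Big(1+w+\frac{7w}{1+w}\Big).$$
This function satisfies $\chi(0)=1$ and $|\chi(w)|\le8e^{-\operatorname{Re}w}$ for $\operatorname{Re}w\ge0$. Now $\gamma(0)=\phi(c)-1$ and $\gamma'(x)=1-\chi(c/u)$. By (8) and dominated convergence, $\|\gamma\|_1\to0$ as $c\to0$. Put $\sigma=\eta/48$, and fix $c$ so that $\|\gamma\|_1\le\sigma^2$. Then $\|\beta\|_1\le3$.

The generating function of $\beta P$ is $y\mapsto\beta(1-p+py)$. Here $u=p(1-y)$, so $\operatorname{Re}(c/u)\ge c/(2p)$ on the disk. By (8), for $p\le1/17$,
$$\|\beta P\|_1\le17p\,e^{-c/(2p)}\le e^{-c/(2p)}.$$

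Expand $\Delta^{\otimes j}=(\gamma+\beta)^{\otimes j}$, and let $\Gamma_j$ be the sum of the terms with at most $j/2$ factors $\beta$. Every term has total mass zero. Since $(1+|\theta|)^3\le j^2\sum_i(1+\theta_i)^3$,
$$\sum_\theta(1+|\theta|)^3|\Gamma_j(\theta)|\le2^jj^3C_13^j\sigma^{j-2}\le C_1\sigma^{-2}\eta^j.$$
Each omitted term has more than $j/2$ factors $\beta$, and $\|\gamma P\|_1\le1$. Therefore $\|(\Gamma_j-\Delta^{\otimes j})P\|_1\le2^je^{-cj/(4p)}$. The lemma follows with $b=c/17$. $\blacksquare$

We turn to the expansion. Let $\mathcal A$ be the complex $\ell_1$ space over isomorphism types $[G]$ of finite graphs. The product $[G][G']=[G\sqcup G']$ makes it a commutative Banach algebra whose unit is the empty graph. Define $a_j(G)$ by the formal identity
$$Z_G(z)=\sum_{T\subset V(G)}z^{|T|}\,[G[T]]=\exp\Big(\sum_{j\ge1}a_j(G)z^j\Big). \tag{9}$$
Each $a_j(G)$ is a real linear combination of graphs with exactly $j$ vertices. The next lemma is proved in Appendix D.

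**Lemma 9.** *Let $G$ have degrees at most $d$, and put $K=3d^22^{d+1}$. Then $\|a_j(G)\|_1\le|G|K^j$. Moreover,*
$$a_j(G)=\sum_{J\text{ connected},\ |J|\le j}\operatorname{ind}(J,G)\,\tilde a_j(J),$$
*where $\tilde a_j(J)$ does not depend on $G$, and $\|\tilde a_j(J)\|_1\le(4K)^j$ when $J$ has degrees at most $d$.*

**Proof of Proposition 7.** Let $\Phi[G]$ be the law of the isomorphism type of the sample of $G$. The linear extension of $\Phi$ is a contractive homomorphism of $\mathcal A$. On finite combinations of graphs, define a second homomorphism by
$$\partial[G]=\sum_{T\subset V(G)}(-1)^{|G|-|T|}[G[T]].$$
Applying the identities $p\delta_1+(1-p)\delta_0=\delta_0+p\Delta$ and $\Delta P=p\Delta$ at each vertex gives
$$\Phi[G]=\sum_Tp^{|T|}\partial[G[T]],\qquad\Phi\partial[G]=p^{|G|}\partial[G].$$
Now apply $\partial$ to the coefficients of (9). Since $\|\partial a_j(G)\|_1\le k(2K)^j$, for $p<1/(2K)$ we obtain
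$$\Phi[G]=\exp\Big(\sum_{j\ge1}p^j\,\partial a_j(G)\Big), \tag{10}$$
and likewise for $G'$. Put $c_j=a_j(G')-a_j(G)$. By Lemma 9, $\|c_j\|_1\le2kK^j$ for all $j$, and $\|c_j\|_1\le\epsilon k(4K)^j$ for $j\le s$.

For each type with $j$ vertices, fix a representative $J$ on $[j]$. For $\theta\in\mathbb Z_+^j$, the blow-up $J(\theta)$ replaces vertex $i$ by a clique of size $\theta_i$, and joins two cliques completely when their vertices are adjacent in $J$. Sampling $J(\theta)$ amounts to thinning $\theta$. Also,
$$\operatorname{wt}(J(\theta))\le|\theta|^3,\qquad\partial[J]=\sum_\theta\Delta^{\otimes j}(\theta)[J(\theta)].$$
Apply Lemma 8 with $\eta=1/(2K)$. Set $\Gamma[J]=\sum_\theta\Gamma_j(\theta)[J(\theta)]$, extend linearly, and define
$$\Lambda=\sum_{j\le s}\partial c_j+\sum_{j>s}\Gamma c_j.$$
This is a real element of $\mathcal A$ with total mass zero, and
$$\sum_J|\Lambda(J)|\operatorname{wt}(J)\le\epsilon k\sum_{j\le s}j^3(8K)^j+2C_0k\sum_{j>s}2^{-j}. \tag{11}$$

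Furthermore, $\Phi\Lambda=\sum_jp^j\partial c_j+\Xi$, where
$$\|\Xi\|_1\le2k\sum_{j>s}K^je^{-bj/p}\le ke^{-bs/(2p)}\le1/k.$$
Here $C$ is chosen so large that $p\le b$, $e^{-b/(2p)}\le1/(2K)$ and $s\ge(4/b)p\log k$.

The positive and negative parts $\Lambda^+$ and $\Lambda^-$ have the same mass $m$. Let $W$ and $W'$ have the compound Poisson laws $\exp(\Lambda^+-m)$ and $\exp(\Lambda^--m)$. Thus $W$ is a disjoint union of Poisson$(m)$ many independent graphs with law $\Lambda^+/m$, and similarly for $W'$. Weight is additive, so (11) gives (7). Finally, by (10),
$$\Phi\big([G]\,e^{\Lambda^+-m}\big)=\Phi\big([G']\,e^{\Lambda^--m}\big)\,e^{\Xi}.$$
The two laws are therefore within total variation $\frac12(e^{1/k}-1)\le1/k$. $\blacksquare$

## Appendix A. Discussions

### A.1 Comparison with previous results

**Conditional sampling.** The distance to the uniform distribution can be estimated to constant accuracy from $O(1)$ conditional samples [CRS15], while it needs order $k/\log k$ ordinary samples [VV11]. By Theorem 3, no Lipschitz functional with constant conditional complexity needs more.

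**Statistics without symmetry.** Consider $k$ distinct labeled points in $\mathbb R^m$, and let $F$ be the leave-one-out error of the nearest neighbor classifier. A 2-probe picks a random point, finds its nearest neighbor and compares the labels. A point is the nearest neighbor of at most $3^m$ others, so (4) holds with $\epsilon=0$ and $N=k/(1+3^m)$. For $m\le\frac12\log k$, the error on the full data set can thus be estimated consistently from $\omega(k/\log k)$ random points, with no distributional assumption.

**Graph parameters.** Deleting the vertices of degree above $d$ changes a Lipschitz parameter by at most $2Ld^{1-\alpha}k$ on $\mathcal G_k$. The radius-$r$ profile of the truncated graph is a function of the original radius-$(r+1)$ profile. So it suffices to verify locality for each bounded degree, where much is known.

- The matching number is local [NO08, EL10].
- The average of a smooth compactly supported function over the adjacency spectrum is local, by polynomial approximation. The corresponding sum is a multiple of a Lipschitz parameter by interlacing.
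- The independence number is not local. There are cubic graphs of large girth whose independence ratio is bounded away from $1/2$ [Bol81], while their bipartite double covers have ratio $1/2$.

**Planar graphs.** Newman and Sohler [NS13] proved the following. For all $\epsilon,d$ there are $r,\eta$ such that, for large $k$, two planar graphs with $k$ vertices, degrees at most $d$ and radius-$r$ profiles within $\eta$ become isomorphic after $\epsilon k$ edge changes. Restrict the minimization in (13) below to planar graphs, truncate degrees as above, and pad with isolated vertices. It follows that a planar $G\in\mathcal G_k$ can be recovered up to isomorphism and $o(k)$ edits whenever $p\log k\to\infty$. This is the network analogue of learning an urn up to relabeling.

### A.2 Open problems

The identity (2) describes the scale $p\asymp1/\log k$. Theorem 1 and Proposition 7 remain valid for small constant $p$, where they place the limit of resolution at subgraphs with $\Theta(p\log k)$ vertices. They do not determine the rate of convergence for a given parameter, such as the matching number.

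Theorem 3 is sharp in $q$ and $k$, and we do not know the best dependence on $\epsilon$. It would also be useful to extend Corollary 6 to property testers, which are stable only on the inputs they reject.

## Appendix B. Proof of Theorem 2

Subtracting a constant, assume $F(\emptyset)=0$. Then $|F|\le(1+L)k$ on $\mathcal G_k$. All minimax risks are nonincreasing in $p$, because a sample can be thinned.

### B.1 Upper bounds

Let $G\in\mathcal G_k$. By Hölder's inequality, a set of $xk$ vertices together with its neighbors has at most $\psi(x)k$ vertices, where $\psi(x)=x+L^{1/\alpha}x^{1-1/\alpha}$. The $r$-fold iterate $\psi_r$ is increasing and concave, with $\psi_r(0+)=0$. This has two consequences.

- For $X\subset V(G)$, we have $\|\pi^{(r)}(G)-\pi^{(r)}(G-X)\|_{\rm TV}\le\psi_r(|X|/k)$.
- At most $\psi_r(Ld^{-\alpha})k$ vertices lie within distance $r$ of a vertex of degree above $d$. Every other vertex has a radius-$r$ ball with at most $(d+1)^r$ vertices.

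Fix $r$ and $d$, put $q=(d+1)^r+1$, and define a probe on inputs $T\subset V(G)$ as follows. It picks a uniform $v\in[k]$ and looks it up. If $v$ is absent, it outputs the special symbol. Otherwise it repeatedly looks up the smallest new vertex adjacent to a found vertex whose distance from $v$, in the subgraph found so far, is less than $r$.

If one of these lookups fails, the probe has found exactly the radius-$r$ ball in $G[T]$, and it outputs the type of that ball. If it finds $q$ vertices first, it outputs "large". The number $M$ of possible outputs depends only on $r$ and $d$.

The lists used by this probe depend on $G$. However, a run on $T\subset S$ can be carried out from $G[S]$ alone, and the weights $\lambda_j$ do not depend on the probe. The estimator of Theorem 1 is therefore a function of the data.

Take $p=A/\log k$ and $t=M\lceil\sqrt k\rceil$. The class $\mathcal G_k$ is closed under taking induced subgraphs, so
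$$\mathbb E\|\hat\pi-\pi^{(r)}(G)\|_{\rm TV}\le4^qe^{-A/64}+\psi_r(Ld^{-\alpha})+\psi_r\Big(\frac{qt}{pk}\Big). \tag{12}$$
The last term vanishes as $k\to\infty$. Let $\hat G$ be the minimum distance estimator
$$\hat G\in\operatorname*{argmin}_{G'\in\mathcal G_k}\|\pi^{(r)}(G')-\hat\pi\|_{\rm TV}. \tag{13}$$
Profiles of smaller radius are marginals of $\pi^{(r)}$. Hence
$$\operatorname{dist}(\hat G,G)\le2\|\hat\pi-\pi^{(r)}(G)\|_{\rm TV}+2^{-r}.$$
Given $\epsilon>0$, choose $r$, then $d$, then $A$ so that $\sup_G\mathbb E\operatorname{dist}(\hat G,G)\le\epsilon^2$ for all large $k$. This proves sufficiency in part 1.

Let $\hat F$ be the midpoint of the range of $F$ on $\{G'\in\mathcal G_k:\operatorname{dist}(G',\hat G)\le\epsilon\}$. This set contains $G$ with probability at least $1-\epsilon$. Therefore
$$\limsup_kR_F(k,A/\log k)\le\tfrac12\delta_F(2\epsilon)+2(1+L)\epsilon.$$
Letting $\epsilon\to0$ gives the upper bound in (2).

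### B.2 Lower bound in (2)

Fix $A$ and let $p=A/\log k$. Along a sequence $k\to\infty$, choose $G,G'\in\mathcal G_k$ with
$$\operatorname{dist}(G,G')\to0,\qquad|F(G)-F(G')|/k\to\delta_F(0+).$$

We first make room for the masks. Fix $d\ge2$ and $\tau\in(0,\frac12)$. Let $G_0$ be obtained from $G$ by deleting the vertices of degree above $d$. Obtain $G_1$ from $G_0$ by deleting each vertex independently with probability $\tau$. Define $G_0'$ and $G_1'$ in the same way.

For a fixed connected $J$, the ratio $\operatorname{ind}(J,G_0)/k$ is the mean under $\pi^{(|J|)}(G)$ of a function bounded in terms of $J$ and $d$. The count $\operatorname{ind}(J,G_1)$ has mean $(1-\tau)^{|J|}\operatorname{ind}(J,G_0)$ and variance $O(k)$. By Chebyshev's inequality, for any fixed $s$ and all large $k$ we can choose realizations with these properties:

- For connected $J$ with $|J|\le s$, we have $\operatorname{ind}(J,G_1)-\operatorname{ind}(J,G_1')=o(k)$.
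- Each of $G_1,G_1'$ has at most $(1-\tau/2)k$ vertices and satisfies $\sum_v\deg(v)^\alpha\le(1-\tau/2)Lk$.
- In each of $G,G'$, the sum of $1+\deg(v)$ over the deleted vertices is at most $2Ld^{1-\alpha}k+2\tau(1+L)k$.

Apply Proposition 7 to $G_1,G_1'$ with a large fixed $s\ge CA$. By (7) and Markov's inequality, for large $k$ each mask has weight at most $\tau\min(1,L)k/2$ with probability at least $1-\tau$. Replace any heavier mask by the empty graph.

Label the vertices of $G_1\sqcup W$ and $G_1'\sqcup W'$ by uniform injections into $[k]$. This gives two priors on $\mathcal G_k$. Given its isomorphism type, the sample is uniformly labeled under both priors. So the two laws of the data are within total variation $2\tau+1/k$.

Put $\kappa=2Ld^{1-\alpha}+2\tau(1+L)+\tau$. The parameter is within $\kappa k$ of $F(G)$ under the first prior, and within $\kappa k$ of $F(G')$ under the second. Writing $\mathbb E$ and $\mathbb E'$ for the two expectations, every estimator satisfies
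$$\mathbb E|\hat F-F(G)|+\mathbb E'|\hat F-F(G')|\ge(1-2\tau-1/k)\,|F(G)-F(G')|.$$
Hence
$$\limsup_kR_F(k,A/\log k)\ge\tfrac12(1-2\tau)\delta_F(0+)-\kappa.$$
Letting $d\to\infty$ and $\tau\to0$ proves (2). The last assertion of part 2 follows from monotonicity in $p$ and a diagonal choice of $A=A_k\to\infty$.

### B.3 Necessity in part 1

Suppose $p\le A/\log k$ for infinitely many $k$. Let $\sigma=\min(1,L)/10$, and let $C$ be the constant of Proposition 7 for $d=2$. Fix $s\ge\max(2,CA)$ with $C2^{-s}\le\sigma/40$.

Let $G$ be a disjoint union of cycles of length $s+1$, and $G'$ a disjoint union of cycles of length $2s+2$. Give both the same number of vertices, namely the largest multiple of $2s+2$ not exceeding $\sigma k$. Their connected induced subgraphs with at most $s$ vertices are paths and occur equally often. Proposition 7 thus applies with $\epsilon=0$.

Replace masks of weight above $\sigma k/4$ by the empty graph, and label at random. We obtain two priors on $\mathcal G_k$ whose data laws are within total variation $0.1+1/k$.

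The number of vertices whose component is an $(s+1)$-cycle is at least $\sigma k-O(1)$ under the first prior, and at most $\sigma k/4$ under the second. This property is determined by the ball of radius $s+1$. For large $k$, the supports of the two priors are therefore at distance at least $2^{-s-2}\sigma$, and no estimator is consistent. $\blacksquare$

## Appendix C. Proof of Theorem 3

**Upper bound.** Let $N=\lceil k/\epsilon^2\rceil$. Consider the population $D=\{(i,X_i):i\in[N]\}$, where the $X_i$ are i.i.d. from $\mu$. Its empirical distribution $\mu_D$ satisfies $\mathbb E\|\mu_D-\mu\|_{\rm TV}\le\epsilon$. Put
$$p=\frac{64\log(4^{q+1}/\epsilon)}{\log k}.$$
If $p>1/2$, draw all $N\le2pN$ samples and output $F(\mu_D)$. From now on assume $p\le1/2$.

For nonempty $D'\subset D$, a conditional sample from $\mu_{D'}$ given $B$ is one lookup, with $[N]\times B$ listed in uniformly random order. Run the given algorithm in this way, clip its estimate to $[0,1]$, and output a bit with that mean. On the empty population the output may be arbitrary.

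This is a $q$-probe. Since $\|\mu_D-\mu_{D'}\|_{\rm TV}\le|D\setminus D'|/N$, it satisfies (4) for the statistic $F(\mu_D)$. For $D'=\emptyset$, (4) is trivial. Corollary 6 then estimates $F(\mu_D)$ with error $2\epsilon$.

Generating the sample $D_p$ takes $\mathrm{Binom}(N,p)$ draws from $\mu$. By Chebyshev's inequality, this exceeds $2pN$ with probability at most $1/(pN)\le\epsilon$, in which case we output $0$. The total error is at most $4\epsilon$, and $2pN$ is of the stated order.

**Lower bound.** We may assume that $s$ exceeds a large absolute constant. A Hamming ball of radius $s/10$ has at most $2^{0.47s}$ points. By the Gilbert–Varshamov argument, there is a linear code $\mathcal C\subset\mathbb F_2^s$ with $|\mathcal C|\le2^{s/2}$ whose dual has minimum distance above $s/10$. By counting, some word $y$ is at distance above $s/10$ from $\mathcal C$.

Let $m=\lfloor k/(2s)\rfloor$. Identify part of $[k]$ with $m$ blocks, each a copy of $[s]\times\{0,1\}$, and define
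$$F(\mu)=\sum_{l=1}^m\max_{x\in\mathcal C}\sum_{i=1}^s\mu(l,i,x_i).$$
This is the maximum of $\mu(B)$ over a family of sets $B$, so it is 1-Lipschitz.

To estimate $F$, draw one point, and score $0$ if it lies in no block. Otherwise draw $O(s/\epsilon^2)$ conditional samples from its block, and score the empirical maximum over $\mathcal C$. By Hoeffding's inequality and a union bound, the bias is at most $\epsilon/2$. Averaging $O(1/\epsilon^2)$ scores gives error $\epsilon$.

We now construct two random urns. The state of a block is its vector $\theta\in\mathbb Z_+^{[s]\times\{0,1\}}$ of ball counts. A word $x$ is represented by one ball at each $(i,x_i)$. Let $\nu$ and $\nu'$ be the laws of this state when $x$ is uniform on $\mathcal C$ and on $\mathcal C+y$, respectively.

Writing $\delta_1=\delta_0+\Delta$, the point mass at the state of $x$ equals $\sum_{I\subset[s]}\Delta_{I,x}$. Here $\Delta_{I,x}$ is $\Delta^{\otimes|I|}$ on the coordinates $(i,x_i)$ with $i\in I$, and $\delta_0$ on all others. It depends on $x$ only through $x_I$, which is uniform under both laws when $|I|\le s/10$. So only the terms with $|I|>s/10$ survive in $\nu-\nu'$.

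In each of these terms, replace $\Delta^{\otimes|I|}$ by the measure $\Gamma_{|I|}$ of Lemma 8 with $\eta=2^{-20}$. Call the result $\Lambda$. It has total mass zero, and for $p=bs/(40\log k)\le b$,
$$\sum_\theta(1+|\theta|)|\Lambda(\theta)|\le2C_02^{-s},\qquad\|(\nu-\nu'-\Lambda)P\|_1\le2^{s+1}e^{-bs/(10p)}\le2k^{-3}. \tag{14}$$

The measures $\nu+\Lambda^-$ and $\nu'+\Lambda^+$ have equal mass. Normalize them, and fill the $m$ blocks independently from the first or from the second. By (14), the rate-$p$ samples of the two random urns are within total variation $k^{-2}$.

By (14) and Markov's inequality, with probability at least $0.99$ the first urn differs by at most $ms/1000$ balls from an urn of $m$ words of $\mathcal C$. The same holds for the second urn and $\mathcal C+y$. On these events both urns have at least $k/3$ balls, and their color distributions satisfy $F\ge0.99$ and $F\le0.91$, respectively.

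Finally, let $1-e^{-\lambda}=p$, and repeat every ball an independent Poisson$(\lambda)$ number of times. The result can be generated from the rate-$p$ sample, using zero-truncated Poisson counts. In random order it is an i.i.d. sample from the color distribution, of independent Poisson size. On the events above, this size exceeds $pk/4$ with probability $1-o(1)$.

An estimator with error $10^{-3}$ from at most $pk/4$ samples, thresholded at $0.95$, would therefore identify the urn with probability at least $0.9$. This contradicts the total variation bound. $\blacksquare$

## Appendix D. Proof of Lemma 9

Let $|z|\le1/K$. We show by induction on $|G|$ that $Z_G(z)$ is invertible in $\mathcal A$ and that
$$\|Z_G/Z_{G-v}-1\|_1\le\tfrac12\qquad\text{for all }v\in V(G). \tag{15}$$
For the empty graph, $Z_G=1$. In general, group the subsets containing $v$ by the component $T$ of $v$ in the induced subgraph. With $N[T]$ denoting $T$ together with its neighbors,
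$$Z_G=Z_{G-v}+\sum_{T\ni v,\ T\text{ connected}}z^{|T|}[G[T]]\,Z_{G-N[T]}.$$

By induction, $Z_{G-N[T]}/Z_{G-v}$ is a product of fewer than $(d+1)|T|$ inverses of ratios as in (15), each of norm at most $2$. There are at most $d^{2j}$ connected sets of size $j$ containing $v$, since each is traced by a walk from $v$ around a spanning tree. The left side of (15) is thus at most
$$\sum_{j\ge1}\big(d^22^{d+1}/K\big)^j=\sum_{j\ge1}3^{-j}=\tfrac12.$$
Invertibility of $Z_G$ follows.

Delete the vertices one at a time and add the logarithms of the successive ratios. This gives a holomorphic logarithm of $Z_G$ on $|z|<1/K$ that vanishes at $0$ and has norm at most $|G|\log2$. Cauchy's estimate yields $\|a_j(G)\|_1\le|G|K^j$.

For the second claim, set
$$\tilde a_j(J)=\sum_{T\subset V(J)}(-1)^{|J|-|T|}a_j(J[T]).$$
By Möbius inversion, $a_j(G)=\sum_{T\subset V(G)}\tilde a_j(G[T])$. Since $Z$ is multiplicative over disjoint unions, $a_j$ is additive. Hence $\tilde a_j(J)=0$ when $J$ is empty or disconnected.

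By (9), $a_j(J[T])$ is a polynomial of degree at most $j$ in the indicators $\mathbf 1\{v\in T\}$. Its mixed difference $\tilde a_j(J)$ over all vertices therefore vanishes when $|J|>j$. In the remaining cases, the first claim gives $\|\tilde a_j(J)\|_1\le2^jjK^j\le(4K)^j$. $\blacksquare$
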